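# The growth rate of subrings of $\mathbb Z^n$ and of orders in number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an asymptotic formula for the number of subrings of index at most $X$ in $\mathbb Z^n$, or in the ring of integers of a number field of degree $n$, for $n=6$, $n=7$ and all sufficiently large $n$. The exponent was previously known only for $n\le5$. The proof reduces the count to an inequality for derivations of Artinian local algebras.

## 1. Introduction

Let $L$ be a commutative ring with additive group $\mathbb Z^n$ and nonzero discriminant. An *order* is a unital subring of finite index. Let $N_L(X)$ count the orders of index at most $X$, and write
$$\zeta_L(z)=\sum_R[L:R]^{-z}=\prod_pZ_p(z).$$
Put
$$a(n)=\max_{1\le d\le n-1}\frac{d(n-1-d)+1}{n-1+d},\qquad c(n)=\max_{1\le d\le n-1}\frac{d(n-1-d)}{n-1+d}.$$
Both fractions increase strictly with $n$, and both maxima are $(3-2\sqrt2)n+O(1)$. We have $a(6)=1$, $c(6)=6/7$, $a(7)=9/8$ and $c(7)=1$.

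**Previous results.** For $L=\mathbb Z^n$ or a ring of integers, the growth of $N_L$ is known for $n=3$ [DW], $n=4$ [N, L] and $n=5$ [KMT]. For $n\ge6$ the best known exponents are those in
$$X^{a(n)}\ll N_{\mathbb Z^n}(X)\ll X^{n/2-7/6+\varepsilon}.$$
The upper bound is due to Kaplan, Marcinek and Takloo-Bighash [KMT]. The lower bound is due to Isham [I], using a construction of Brakenhoff [B]. A lower bound for $\mathbb Z^6$, credited to Chinta and Takloo-Bighash, is recorded in [IK]. Sulca [S] proved that number fields of degree $n$ have the same exponent as $\mathbb Z^n$. The abscissa of convergence of $Z_p$ is known to be at least $c(n)$ [I, BS]. The exact growth and the exact local abscissa are posed as open questions in [I]; see [BS] for a 2026 account.

**Theorem 1.** *There is an absolute constant $n_0$ such that the following hold, with constants $C_L,\eta>0$ depending on $L$.*

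1. *If $n=7$ or $n\ge n_0$, then $N_L(X)=C_LX^{a(n)}+O(X^{a(n)-\eta})$.*
2. *If $n=6$, then $N_L(X)\sim C_LX(\log X)^{r_2}$. Here $r_2$ is the number of Galois orbits on unordered pairs of distinct homomorphisms $L\to\overline{\mathbb Q}$, so $r_2=15$ for $\mathbb Z^6$.*
3. *If $n\in\{6,7\}$ or $n\ge n_0$, then every $Z_p$ has abscissa of convergence $c(n)$.*
4. *For every $n\ge6$, $N_L(X)\ll_{L,\varepsilon}X^{3(n-1)/8+\varepsilon}$.*

The new content lies in the upper bounds. We do not compute $n_0$. For $8\le n<n_0$ the exact exponent remains open, although (4) improves the known upper bound there.

**Method.** Our problem is related to the study by Picavet and Picavet-L'Hermitte [PP] of when $R\subseteq R^n$ has finitely many intermediate rings. They reduce the question to Artinian local factors. Fields contribute finitely many subalgebras, indexed by set partitions [PP, Prop. 2.1]. Families of subalgebras come from nilpotents, the model being a square-zero extension, where every intermediate module is a ring [PP, Prop. 5.3].

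Our proof also reduces to Artinian local algebras. An order is enlarged continuously along a filtration of its Artinian special fibre until that fibre is reduced. The parameters lost on the way are bounded by derivations of the fibre (§2). Sections 3–5 find efficient filtrations, and §6 proves Theorem 1. The passage to $p$-adic counting follows [GSS, dSG]. The use of a few general elements in §5 is in the spirit of Sims [Si] and Poonen [P].

## 2. Reduction to Artinian algebras

Let $k$ be an algebraically closed field of characteristic zero and $B$ a finite-dimensional commutative $k$-algebra. A *filtration* $\theta$ is given by a basis with real weights $\theta_i\ge0$, not all zero, such that the spans $F^r$ of the basis vectors of weight at least $r$ satisfy $F^rF^{r'}\subseteq F^{r+r'}$. For $u\ne0$ put $\theta(u)=\max\{r:u\in F^r\}$.

Let $\operatorname{Der}^r$ be the space of $k$-derivations $D$ with $DF^{r'}\subseteq F^{r'+r}$ for all $r'$, and let $\operatorname{Der}^+=\bigcup_{r>0}\operatorname{Der}^r$. Define
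$$|\theta|=\sum_i\theta_i,\qquad\theta_{\max}=\max_i\theta_i,\qquad\rho=\int_0^\infty\dim\operatorname{Der}^r\,dr.$$
Call a pair $(\alpha,\beta)$ of nonnegative numbers *$n$-admissible* if, for every $k$, every local $k$-algebra of dimension between $2$ and $n$ has a filtration with
$$\rho+\beta\theta_{\max}\le\alpha|\theta|.\tag{1}$$

**Theorem 2.** *Let $(\alpha,\beta)$ be $n$-admissible and put $N=\binom n2$. For every prime $p$, the number of orders $R$ such that $L/R$ has order $p^e$ and exponent $p^\lambda$ is at most*
$$C(e+1)^Np^{\alpha e-\beta\lambda},$$
*where $C$ depends only on $L,\alpha,\beta$.*

### An inequality over a valuation ring

Let $\mathbb K=k((t^{\mathbb R}))$ be the Hahn series field, with valuation $v$, valuation ring $A$ and maximal ideal $\mathfrak n$. Let $\partial_1,\dots,\partial_N$ be derivations of $k$, acting coefficientwise on $\mathbb K^n$. Here an *order* means an $A$-subalgebra $R\subseteq A^n$ that is free of rank $n$.

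Choose a basis $r_i$ of $R$. Let $e(R)$ be the valuation of its determinant, and let $\lambda(R)$ be the least $\lambda$ with $t^\lambda A^n\subseteq R$. Write $\partial_ar_i=\sum_j\omega^a_{ij}r_j$, and regard $\omega$ as an $N\times n^2$ matrix. Let $J(R)$ be the maximum of $-v(\Delta)$ over all minors $\Delta$ of $\omega$, including the empty minor $1$.

By Smith normal form, $J(R)$ is the valuation of the determinant of the lattice $\{\xi\in A^N:\sum\xi_a\partial_a\text{ preserves }R\}$. So it does not depend on the basis.

**Lemma 3.** *If $(\alpha,\beta)$ is $n$-admissible, then $\Phi(R):=J(R)+\beta\lambda(R)-\alpha e(R)\le0$.*

*Proof.* We first show that each $R\ne A^n$ lies strictly inside an order $R'$ with $\Phi(R')\ge\Phi(R)$.

The discriminant of $R$ is not a unit, so $B=R/\mathfrak nR$ is not reduced. Choose a filtration satisfying (1) on a nonreduced local factor, and give the other factors weight zero. This does not change $\rho$. Lift the weighted basis to a basis $r_i$ of $R$, and put
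$$R_\varepsilon=\bigoplus_iA\,t^{-\varepsilon\theta_i}r_i.$$
A structure constant $\gamma_{ij}^l$ is thereby multiplied by $t^{\varepsilon(\theta_l-\theta_i-\theta_j)}$. If $\gamma_{ij}^l$ is a unit, this exponent is nonnegative. So $R_\varepsilon$ is a ring for small $\varepsilon>0$, and it lies in $A^n$ by integrality. Clearly
$$e(R_\varepsilon)=e(R)-\varepsilon|\theta|,\qquad\lambda(R_\varepsilon)\ge\lambda(R)-\varepsilon\theta_{\max}.$$

After changing the $\partial_a$ by a matrix in $\mathrm{GL}_N(A)$, the nonintegral rows of $\omega$ are $t^{-f_a}D_a$. Here $f_a>0$, $\sum f_a=J(R)$, and the $D_a$ are integral with linearly independent reductions. The derivation $t^{f_a}\partial_a$ preserves $R$ and sends $A$ into $\mathfrak n$. It therefore induces a $k$-linear derivation of $B$, with matrix $\overline D_a$. Let $\mathfrak h$ be the span of these derivations.

Order the positions $(i,j)$ by increasing $\theta_j-\theta_i$, and put $\mathfrak h$ in echelon form. Exactly $\dim(\mathfrak h\cap\operatorname{Der}^r)$ pivots have $\theta_j-\theta_i\ge r$. Hence the sum of $\theta_j-\theta_i$ over the pivots is at most $\rho$. The corresponding minor of $\omega$ has valuation $-J(R)$. Passing to $R_\varepsilon$ multiplies $\omega^a_{ij}$ by $t^{\varepsilon(\theta_j-\theta_i)}$, so
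$$J(R_\varepsilon)\ge J(R)-\varepsilon\rho.$$
By (1), $\Phi(R_\varepsilon)\ge\Phi(R)$.

Next, any two orders $R'\subseteq R''$ have bases $r_i$ and $t^{-\delta_i}r_i$ with $\delta_i\ge0$. Hence
$$|\Phi(R')-\Phi(R'')|\le(N+\alpha+\beta)\bigl(e(R')-e(R'')\bigr).\tag{2}$$
Consider a chain of orders $R_\iota\supseteq R$ with $\Phi(R_\iota)\ge\Phi(R)$. The additive norms $u\mapsto\max\{r:u\in t^rR_\iota\}$ increase uniformly to a norm, the error being at most $e(R_\iota)-\inf_\iota e(R_\iota)$. Since $\mathbb K$ is spherically complete, the limit norm has an orthogonal basis [BGR, §2.4.4]. Since the value group is $\mathbb R$, its unit ball is free, and so is an order. By (2), this order also has $\Phi\ge\Phi(R)$.

Zorn's lemma now gives a maximal order among those containing $R$ with $\Phi\ge\Phi(R)$. By the first part it is $A^n$, and $\Phi(A^n)=0$. ∎

### Proof of Theorem 2

Choose a basis $1,b_1,\dots,b_{n-1}$ of $L$. Every order of $L\otimes\mathbb Z_p$ has a basis consisting of $1$ and elements $\sum_jM_{ij}b_j$, with $M$ upper triangular. An integral nonsingular $M$ gives an order exactly when the structure constants $\gamma(M)$, which are rational functions of $M$, are integral. Then $e=v(\det M)$ and $\lambda=-\min v((M^{-1})_{ij})$. Put
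$$\Omega=\bigwedge_{i\le j}(dM\cdot M^{-1})_{ij}=\prod_jM_{jj}^{-j}\bigwedge_{i\le j}dM_{ij}.$$
The matrices giving one order have $|\Omega|$-measure $(1-1/p)^{n-1}\ge2^{-n}$. It therefore suffices to bound the measure of the set of such $M$ with given $e,\lambda$.

By Hironaka's theorem there is a proper birational map $Y\to\mathbb A^N_{\mathbb Q}$, with $Y$ smooth and covered by finitely many affine charts of the following kind. Each chart has étale coordinates $y_1,\dots,y_N$ with a common zero. On it, the Jacobian, the $M_{jj}$, the nonzero $\gamma$ and the nonzero entries of $M^{-1}$ are units times Laurent monomials in $y$.

Fix a chart. For such a function $f$, let $v_f(\mathbf j)$ be the linear form giving the valuation of its monomial when $v(y_i)=j_i$. Write $\Omega=\text{unit}\cdot\prod y_i^{w_i}\bigwedge dy_i/y_i$, and put $w(\mathbf j)=\sum w_ij_i$.

Suppose $\mathbf j\in\mathbb Z_{\ge0}^N$ and all $v_\gamma(\mathbf j)\ge0$. Expand functions at the common zero, and substitute $y_i=t^{j_i}z_i$. Take $k$ to be an algebraic closure of the fraction field of $\overline{\mathbb Q}[[z_1,\dots,z_N]]$, and $\partial_i=z_i\,\partial/\partial z_i$. We obtain an order in $L\otimes A\cong A^n$. One minor of its matrix $\omega$ is $\Omega(\partial_1,\dots,\partial_N)$, of valuation $w(\mathbf j)$. Lemma 3 gives
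$$w(\mathbf j)+\alpha v_{\det M}(\mathbf j)+\beta v_g(\mathbf j)\ge0\tag{3}$$
for each nonzero entry $g$ of $M^{-1}$. By Farkas' lemma, the left side is a nonnegative combination of the forms $j_i$ and $v_\gamma$.

For all but finitely many $p$, the resolution and its charts extend over $\mathbb Z_p$. Outside a null set, each integral $M$ then lifts to an integral point of some chart. The units have valuation zero there, and $y$ is locally measure preserving with fibres of uniformly bounded size.

For each remaining $p$, compactness covers the preimage of $\mathbb Z_p^N$ by finitely many compact open subsets of charts on which $y$ is injective. On these sets the units have bounded valuation and the $v(y_i)$ are bounded below.

In both cases put $j_i=\max(0,v(y_i))$. The points with given $\mathbf j$ have measure $O(p^{-w(\mathbf j)})$. If one of them gives an order with invariants $e,\lambda$, then
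$$w(\mathbf j)\ge-\alpha e+\beta\lambda-c_p,\qquad w(\mathbf j)\ge\sum_ij_i-ne-c_p,$$
where $c_p$ is a constant that vanishes for almost all $p$. The first inequality comes from the Farkas form of (3). The second holds because the Jacobian is regular. Since $\lambda\le e$, the total measure is
$$\ll p^{\alpha e-\beta\lambda}\sum_{\mathbf j}2^{-\max(0,\ \sum j_i-(n+\beta)e)}\ll(e+1)^Np^{\alpha e-\beta\lambda}.\qquad∎$$

## 3. The filtration of a general element

In §§3–5, $B$ is local with maximal ideal $\mathfrak m$ of dimension $m\ge1$, and socle $S$ of dimension $s$. Call a filtration *$n$-good* if it satisfies (1) for both $(a(n),\frac12)$ and $(c(n),0)$. Taking $d=s$ in the definitions shows that a filtration is $n$-good for all $n>m$ if
$$\theta_{\max}=2,\qquad|\theta|=m+s,\qquad\rho\le s(m-s).\tag{4}$$

We use two elementary facts.

**Costs.** Let nonzero elements $z_1,\dots,z_g\in\mathfrak m$ generate $B$. Let $V_i$ be the space of values $Dz_i$, for $D\in\operatorname{Der}^+$ killing $z_1,\dots,z_{i-1}$. Then $\dim\operatorname{Der}^r\le\sum_i\dim(V_i\cap F^{\theta(z_i)+r})$ for $r>0$. Hence
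$$\rho\le\sum_i\int_{\theta(z_i)}^\infty\dim(V_i\cap F^r)\,dr.$$
We call the $i$th term the *cost* of $z_i$. It is at most $\sum_j(\theta_j-\theta(z_i))^+$, where $r^+=\max(r,0)$.

**Constant rank.** Suppose a linear map $\varphi_x$ depends linearly on $x$ and has constant rank near a smooth point $x$ of a subvariety. Then $\varphi_y(\ker\varphi_x)\subseteq\operatorname{im}\varphi_x$ for every tangent vector $y$ at $x$. To see this, differentiate $\varphi_xu=0$ along a local section $u$ of the kernel bundle.

### The construction

Take ideals $T\subseteq I\subseteq\mathfrak m$ with $I\ne0$ and $I^2T=0$. Put
$$K=\{z\in I:Iz\subseteq T\},\qquad W=I/K.$$
Choose a general $x\in\mathfrak m$ and decompose $W$ into Jordan blocks $u,xu,\dots,x^{\ell-1}u$. Give $x^iu$ the *degree* $2i+1-\ell$. Let $W_j$ be the span of the basis vectors of degree at least $j$. Multiplication induces a pairing $W\times W\to I/T$.

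**Lemma 4.** *We have $\mathfrak mW_j\subseteq W_{j+1}$. If $i+j>0$, then $W_i$ and $W_j$ pair to zero.*

*Proof.* All general elements of $\mathfrak m$ have the same Jordan type on $W$. So every $y\in\mathfrak m$ acts as a tangent vector to the conjugacy class of $x$, that is, as an element of $\operatorname{im}(\operatorname{ad}x)$. It also commutes with $x$. Complete $x$ to an $\mathfrak{sl}_2$-triple whose weights are the degrees. In any finite-dimensional $\mathfrak{sl}_2$-module, the kernel and image of the raising operator meet only in positive weights. Applied to $\operatorname{End}(W)$, this proves the first claim.

Suppose the degrees of $x^iu$ and $x^{i'}u'$, in blocks of lengths $\ell,\ell'$, have positive sum. Then $i+i'\ge\min(\ell,\ell')$. Moving all powers of $x$ to the shorter block shows that they pair to zero. ∎

Let $G_0=B$, and let $G_1,G_2,G_3,G_4$ be the preimages in $I$ of $W_{-1},W_0,W_1,W_2$. Lemma 4 gives $\mathfrak mG_i\subseteq G_{i+1}$ for $1\le i\le3$, and $G_iG_j\subseteq T$ for $i+j\ge5$. Also $IG_2^2\subseteq G_3G_2\subseteq T$, so $G_2^2\subseteq K\subseteq G_4$.

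For $j\ge5$, let $G_j$ be the sum of all products of $G_1,\dots,G_4$ whose indices total at least $j$. In such a product, the shortest initial segment with total at least $5$ lies in $T$ and has total at most $8$. Thus $G_5\subseteq T$ and $G_{13}\subseteq I^2T=0$.

So $F^r=G_{\lceil2r\rceil}$ is a filtration with $\theta_{\max}\le6$, and $F^r\subseteq T$ for $r>2$. The weights are $0$ on $B/I$ and at least $2$ on $K$. On $W$ they lie in $[0,2]$ and are symmetric about $1$. Summing over the weights of $\mathfrak m$ gives
$$|\theta|\ge\dim W+2\dim K,\qquad\sum_i(2-\theta_i)^+=\dim W+2\dim(\mathfrak m/I).\tag{5}$$

### The socle filtration

Take $I=\mathfrak m$ and $T=0$. Then $K=S$, $\theta_{\max}=2$ and $|\theta|=m+s$. Lift the generators of the blocks of lengths $\ell_i\ge2$ to $u_1,\dots,u_\nu$. Lift the blocks of length one to $y_1,\dots,y_b$.

In characteristic zero, $j$th powers span $\mathfrak m^j$. So we may assume that $x^j\notin S$ whenever $\mathfrak m^j\not\subseteq S$, and $x^j\ne0$ whenever $\mathfrak m^j\ne0$. If $\nu>0$, the class of $x$ therefore generates a cyclic $k[x]$-submodule of $W$ of maximal length. Such a submodule is a direct summand, so we can take $u_1=x$.

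We have $\theta(u_i)=\frac12$ if $\ell_i=2$, and $\theta(u_i)=0$ otherwise. Hence
$$2-\theta(u_i)\le\tfrac34\ell_i.\tag{6}$$

**Lemma 5.** *For the socle filtration, $\rho\le bs+\sum_i\operatorname{cost}(u_i)$.*

*Proof.* List the $u_i$, then the $y_j$, then a basis of $S$. The last have cost zero. Suppose $D\in\operatorname{Der}^+$ kills every $u_i$. It then kills $S$ and all $x^ju_i$. So $DF^{3/2}=0$ and $D\mathfrak m\subseteq F^{3/2}$.

For $z\in\mathfrak m$, Lemma 4 gives $zy_j\in F^{3/2}$. Also $y_jDz\in F^{5/2}=0$. Hence $zDy_j=0$. Thus $Dy_j\in S$, and each $y_j$ costs at most $s$. ∎

**Proposition 6.** *The socle filtration satisfies $\rho+1\le\frac38\max(m,2)\,|\theta|$. Hence $(\frac38(n-1),\frac12)$ is $n$-admissible for $n\ge3$.*

*Proof.* The case $m=1$ is immediate. Since all weights are at most $2$, (6) shows that $u_i$ costs at most $(1-\theta(u_i)/2)|\theta|\le\frac38\ell_i|\theta|$.

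As $m=\sum\ell_i+b+s$, it remains to check that $bs+1\le\frac38(b+s)(m+s)$. This is clear for $(b,s)=(0,1)$. Otherwise it follows from
$$\tfrac38(b+s)(b+2s)-bs=\tfrac18(3b^2+bs+6s^2)\ge1.\qquad∎$$

## 4. Small algebras

**Proposition 7.** *If $n\in\{6,7\}$ and $m<n$, then $B$ has an $n$-good filtration.*

*Proof.* Besides (4), the following conditions suffice, because $a(n)\ge1$, $c(n)\ge6/7$ and $m\le6$:
$$\theta_{\max}=2,\qquad|\theta|=m+1,\qquad\rho\le m.\tag{7}$$
We use the Jordan blocks of $W=\mathfrak m/S$. As $\dim W\le5$, we have $\nu\le2$. If $\nu=0$, Lemma 5 gives (4). In the other cases we choose new weights.

*One block of length $\ell\ge2$.* Give $x^i$ weight $2i/(\ell+1)$ for $i\le\ell$, give the $y_j$ weight $1$, and give $S$ weight $2$. This is a filtration because $x^{\ell+1}$, $xy_j$ and $y_iy_j$ lie in $S$. It has $|\theta|=m+s$, and $x$ costs at most $m+s-2m/(\ell+1)$.

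If $D\in\operatorname{Der}^+$ kills $x$, then $Dy_j\in xk[x]+S$ and $xDy_j=0$. Since $x^{\ell+1}\ne0$, this forces $Dy_j\in S$. Adding the costs gives
$$\rho\le s(m-s)-(\ell-1)\Bigl(s-\frac m{\ell+1}\Bigr).$$
For $s\ge2$ this gives (4). For $s=1$ it gives (7), since $(\ell-1)(5-\ell)\le\ell+1$ for every integer $\ell$.

*Blocks $(2,2)$ or $(2,2,1)$.* Write $u=u_2$. Here $x^3\in S$, so $\mathfrak m^4=0$. If $b=0$, Lemma 4 shows that $\mathfrak mW$ is spanned by $x^2,xu$.

If $b=1$, then $s=1$, and $\mathfrak mW$ embeds in the dual of $W/\mathfrak mW$. So again $\dim\mathfrak mW=2$. Choose $y$ representing a nonzero element of $W/\mathfrak mW$ that pairs to zero with $\mathfrak mW$. Then $\mathfrak my\subseteq S$, and $x,u,y,x^2,xu$ is a basis of $W$.

Give $x,u$ weight $\frac23$, give $y$ (if present) weight $1$, give $x^2,xu$ weight $\frac43$, and give $S$ weight $2$. This is a filtration with $|\theta|=m+s$, and $x$ costs at most $s+m/3$.

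Write $u^2\equiv\gamma x^2+\delta xu\pmod S$. If $D\in\operatorname{Der}^+$ kills $x$, then $(2u-\delta x)Du=0$. This condition is nontrivial on $F^{4/3}$, because $x(2u-\delta x)\notin S$. So $u$ costs at most $s+m/3-2/3$. If $D$ also kills $u$, then $Dy\in F^{4/3}$ is annihilated by $x,u,y$, so $y$ costs at most $s$.

For $(m,s,b)=(5,1,0)$, $(6,1,1)$ and $(6,2,0)$ we get $\rho\le14/3$, $19/3$ and $22/3$ respectively. The first case satisfies (7). In the others $n=7$, and both $\rho\le|\theta|$ and $\rho+1\le\frac98|\theta|$ hold.

*Blocks $(3,2)$.* Here $n=7$, $\mathfrak m^5=0$, and $\mathfrak m$ has basis $x,x^2,x^3,x^4,u,xu$. Subtracting a multiple of $x^2$ from $u$, we may assume $x^2u=0$. The algebra is not monogenic, so $\mathfrak m^2$ is spanned by $x^2,xu,x^3,x^4$. As $x^2u^2=0$, we can write $u^2=\delta xu+\gamma x^3+\gamma'x^4$. Moreover $\gamma\ne0$, because $xu\notin S$.

The weights $1,2,3,4,1,2$ define a filtration with $|\theta|=13$, and $x$ costs at most $7$. If $Dx=0$, then $x^2Du=0$ and $(2u-\delta x)Du=0$. Evaluating on $x^2$ and $xu$ shows that these conditions are independent on the four-dimensional space $F^2$. So $u$ costs at most $2+2+1$. Hence $\rho\le12\le|\theta|$ and $\rho+2\le\frac98|\theta|$. ∎

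## 5. Large algebras

We need a measure of the size of an approximate socle. Let $\Sigma(\tau)$ be the maximum of $\dim K$ over ideals $I,K,T\subseteq\mathfrak m$ satisfying
$$IK\subseteq T,\qquad\dim(\mathfrak m/I)\le\tau,\qquad\dim T\le\tau.$$
All annihilators below are taken in $\mathfrak m$.

**Lemma 8.** *Let $m$ be large, $\tau\ge m^{3/4}$, $q=\lceil m^{1/4}\rceil$ and $h=\lfloor m^{1/3}\rfloor$. There is an $h$-dimensional subspace $H\subseteq\mathfrak m$ such that each $q$-dimensional subspace of $H$ has annihilator of dimension at most $\Sigma(\tau)$.*

*Proof.* Let $Z\subseteq\mathfrak m^{\oplus q}$ be the closed set of tuples whose annihilator has dimension greater than $\Sigma(\tau)$. We claim that $Z$ has codimension greater than $\tau$.

Otherwise, take a general point $(x_1,\dots,x_q)$ of a component of codimension at most $\tau$. Put $K_i=\operatorname{Ann}(x_1,\dots,x_i)$ and $K_0=\mathfrak m$. For some $i$, the ideal $T=x_iK_{i-1}\cong K_{i-1}/K_i$ has dimension at most $m/q\le\tau$.

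Consider the $y\in\mathfrak m$ for which the vector with $y$ in position $i$ and zero elsewhere is tangent to the component. They form a subspace of codimension at most $\tau$. The constant rank fact, applied to $z\mapsto(x_1z,\dots,x_iz)$, gives $yK_i\subseteq T$ for these $y$. So the ideal $\{y\in\mathfrak m:yK_i\subseteq T\}$ has codimension at most $\tau$. Hence $\dim K_q\le\dim K_i\le\Sigma(\tau)$, a contradiction.

A $q\times h$ matrix of rank $q$ defines a linear surjection $\mathfrak m^{\oplus h}\to\mathfrak m^{\oplus q}$. The preimage of $Z$ has codimension greater than $\tau$. These matrices form a variety of dimension $qh\le\tau$, so a general $h$-tuple lies in none of the preimages. Let $H$ be its span. ∎

**Proposition 9.** *There is an $m_0$ such that every $B$ with $m\ge m_0$ has an $(m+1)$-good filtration.*

*Proof.* Suppose there is a sequence of counterexamples with $m\to\infty$. All asymptotic notation refers to this sequence. Put $\sigma_0=\sqrt2-1$ and $\kappa=3-2\sqrt2$, so that
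$$\kappa(1+\sigma)-\sigma(1-\sigma)=(\sigma-\sigma_0)^2.\tag{8}$$

**Step 1. If $m^{3/4}\le\tau=o(m)$, then $\Sigma(\tau)\sim\sigma_0m$.**

Choose $I_0,K_0,T_0$ attaining $\Sigma(\tau)$, and a general $z\in T_0$. The ideal $\operatorname{Ann}(z)$ has codimension at most $\tau$. By constant rank, $\operatorname{Ann}(z)T_0\subseteq\mathfrak mz$, so $\operatorname{Ann}(z)^2T_0=0$.

Apply the construction of §3 to $I=I_0\cap\operatorname{Ann}(z)$ and $T=T_0\cap I$. The resulting $K$ contains $K_0\cap I$. Put
$$P=\mathfrak m^2+F^2,\qquad\dim K=\sigma m,\qquad\Sigma(\tau)=\sigma'm,\qquad\dim(P/F^2)=\Delta m.$$
Then $\sigma'\le\sigma+o(1)$. The filtration is not good, and $\theta_{\max}\le6$. So (5) gives
$$\rho\ge(\kappa(1+\sigma)-o(1))m^2.\tag{9}$$

For an upper bound, choose a basis of $\mathfrak m$ adapted both to the filtration and to $\mathfrak m^2$. Let $z_1,z_2,\dots$ be its members outside $\mathfrak m^2$; they generate $B$. Of the omitted members, $\Delta m$ have weight at most $3/2$. By (5),
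$$\sum_j(2-\theta(z_j))^+\le(1-\sigma-\Delta/2+o(1))m.$$

Compute costs using a basis of the space $H$ of Lemma 8, followed by the $z_j$. Put $Y_j=Hz_1+\dots+Hz_j$. For all but $m/(h-q)$ indices $j$, we have $\dim(Y_j/Y_{j-1})\le h-q$. For such an index, some $q$-dimensional $H'\subseteq H$ satisfies $H'z_j\subseteq Y_{j-1}$. A derivation $D$ killing $H,z_1,\dots,z_{j-1}$ kills $Y_{j-1}$, so $H'Dz_j=0$. Thus $z_j$ costs at most $\Sigma(\tau)(2-\theta(z_j))^++4\tau$.

The remaining $o(m)$ elements of the list cost $O(m)$ each. Therefore
$$\rho\le\bigl(\sigma'(1-\sigma-\Delta/2)+o(1)\bigr)m^2.$$
With (8) and (9), this forces $\sigma\to\sigma_0$, $\sigma'\to\sigma_0$ and $\Delta\to0$.

**Step 2. We have $s\ge(\sigma_0-o(1))m$ and $\mu:=\dim((\mathfrak m^2+S)/S)=o(m)$.**

Keep the filtration of Step 1, with $\tau=m^{3/4}$. Counting in each Jordan block gives
$$\dim W_2\le\dim(xW/W_2)\le\Delta m.$$
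So $\dim(P/K)=o(m)$ and $\dim P\sim\sigma_0m$. Since $W_1\subseteq xW$, we have $F^{3/2}\subseteq P$. By symmetry of the degrees, $F^1$ has codimension $o(m)$.

For $r>1$, elements of $\operatorname{Der}^r$ send $F^1$ into $T$, so $\dim\operatorname{Der}^r=o(m^2)$. Elements of $\operatorname{Der}^+$ send $F^2$ into $T$ and $F^1$ into $P$. Hence
$$\mathcal D=\{D\in\operatorname{Der}^+:DP=0,\ D\mathfrak m\subseteq P\}$$
has codimension $o(m^2)$ in $\operatorname{Der}^+$. Thus $\rho\le\dim\mathcal D+o(m^2)$. With $g=\dim(\mathfrak m/P)$, (8) and (9) give
$$\dim\mathcal D\ge g\dim P-o(m^2).\tag{10}$$

Every $D\in\mathcal D$ satisfies $zDz'+z'Dz=0$ for $z,z'\in\mathfrak m$. In particular it takes values in $Q_0=P\cap\operatorname{Ann}(P)$. Choose a basis $w_1,\dots,w_g$ of $\mathfrak m$ modulo $P$, one element at a time, so that the spaces $Q_i=Q_0\cap\operatorname{Ann}(w_1,\dots,w_i)$ decrease strictly until they reach $P\cap S$.

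If $D$ kills $w_1,\dots,w_i$, then $Dw_{i+1}\in Q_i$. Put $f=\dim(P/(P\cap S))$. For large $m$ we have $f\le\dim P<g$, so
$$\dim\mathcal D\le\sum_{i=0}^{g-1}\bigl(\dim P-\min(i,f)\bigr)\le g\dim P-\binom f2.$$
By (10), $f=o(m)$. Both claims follow.

**Step 3. The socle filtration is good.**

Apply Step 1 with $\tau=\max(m^{3/4},2\mu)$. Together with Step 2, this gives $\Sigma(2\mu)\le\frac43s$ for large $m$.

Now use the socle filtration. Both $F^{3/2}/S$ and $\mathfrak m/F^1$ have dimension $\dim W_1\le\mu$. For $u\in\mathfrak m$, consider the ideals
$$I_u=\{y\in F^1:uy\in S\},\qquad T_u=uF^{3/2}.$$
The first has codimension at most $2\mu$ in $\mathfrak m$, and the second has dimension at most $\mu$.

For $D\in\operatorname{Der}^+$ and $y\in I_u$ we have $D(uy)=0$, so $yDu=-uDy\in T_u$. All values $Du$ therefore lie in the ideal $\{z\in\mathfrak m:I_uz\subseteq T_u\}$. This ideal has dimension at most $\Sigma(2\mu)\le\frac43s$. By Lemma 5 and (6),
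$$\rho\le bs+\tfrac43s\sum_i(2-\theta(u_i))\le s\Bigl(b+\sum_i\ell_i\Bigr)=s(m-s).$$
So (4) holds, a contradiction. ∎

We may take $m_0\ge2$. Choose $n_0\ge7$ with $c(n_0)\ge3m_0/8$. For $n\ge n_0$, Proposition 6 covers the algebras with $m<m_0$, and Proposition 9 covers the rest. With Proposition 7, this proves:

**Corollary 10.** *If $n\in\{6,7\}$ or $n\ge n_0$, both $(a(n),\frac12)$ and $(c(n),0)$ are $n$-admissible.*

## 6. Proof of Theorem 1

Put $m=n-1$ and $a=a(n)$.

**The local abscissa.** Theorem 2 with $(c(n),0)$ shows that $Z_p(z)$ converges for $\operatorname{Re}z>c(n)$. Conversely, as Brakenhoff observed, every subgroup between $\mathbb Z+p^{2j}L$ and $\mathbb Z+p^jL$ is a ring. The direct summands of corank $d$ in $(\mathbb Z/p^j)^m$ give at least $p^{jd(m-d)}$ such rings of index $p^{j(m+d)}$. This proves (3).

**Orders with $\lambda\ge3$.** Suppose $(\alpha,\frac12)$ is $n$-admissible and $\operatorname{Re}z\ge\alpha-1/(12n)$. Since $e\le n\lambda$, Theorem 2 bounds their contribution to $Z_p(z)$ by
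$$O\Bigl(\sum_{\lambda\ge3}\lambda^{N+1}p^{-5\lambda/12}\Bigr)=O(p^{-5/4}).\tag{11}$$

**Orders with $\lambda\le2$.** For each $p$ there are finitely many, so we may assume $p\nmid\operatorname{disc}L$. Given such an order $R\subseteq L\otimes\mathbb Z_p$, let $E$ be its image in $L/pL$, and put $V=\{\overline u:pu\in R\}$. Then $V$ is an $E$-submodule containing $E$. The ring $R$ contains the Teichmüller lifts of $E$, which are limits of powers of its elements. So $(E,V)$ determines $R$.

After extension to $\overline{\mathbb F}_p$, the subalgebras $E$ correspond to Frobenius-stable partitions of $n$ points; compare [PP, Props. 2.1 and 6.1]. Their number is therefore bounded.

Write $E=\prod\mathbb F_{p^{f_i}}$. Let the $i$th component of $L/pL$ have dimension $m_i+1$ over $\mathbb F_{p^{f_i}}$, and let $V$ have codimension $d_i\le m_i$ there. Counting subspaces shows that these orders contribute $O(p^\phi)$ to $Z_p(a)$, where
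$$\phi=\sum_if_i\bigl(d_i(m_i-d_i)-a(m_i+d_i)\bigr).$$
Each bracket with $m_i\ge1$ is at most $-1$. Equality holds only in two situations:

- $m_i=m$ and $d_i$ attains the maximum defining $a(n)$;
- $n=6$ and $(m_i,d_i)=(1,0)$.

In particular, the proper orders with $\lambda\le2$ contribute $O(p^{-1-(z-a)})$ for real $z>a$. Combine this with (11) and Proposition 6, noting that $a\le3m/8$. The Euler product then converges for $z>3m/8$, which proves (4).

**The main terms.** The maximizing value $d_0$ is unique. Indeed, with $e=m+d$, the fraction defining $a(n)$ equals
$$3m-e-\frac{2m^2-1}{e}.$$
This is strictly concave in $e$. A tie would require $e(e+1)=2m^2-1$, which is impossible by parity.

Put $e_0=m+d_0$ and $u_0=d_0(m-d_0)$, so that $a=(u_0+1)/e_0$. When $E=\mathbb F_p$, every $V\supseteq E$ occurs. There are $p^{u_0}(1+O(1/p))$ such $V$ of codimension $d_0$.

Let $n=7$ or $n\ge n_0$. By Corollary 10 and the estimates above, there is $\eta>0$ such that
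$$Z_p(z)=1+p^{u_0-e_0z}+O(p^{-1-\eta})\qquad(\operatorname{Re}z\ge a-\eta).$$
The error bound applies to the sum of the absolute values of the remaining terms. Hence $\zeta_L(z)=\zeta(e_0z-u_0)\Psi(z)$, where the Dirichlet series $\Psi$ converges absolutely to the left of $a$ and $\Psi(a)>0$. Convolve its coefficients with
$$\sum_{j^{e_0}\le X}j^{u_0}=\frac{X^a}{u_0+1}+O(X^{a-1/e_0}).$$
After decreasing $\eta$, this proves (1), with $C_L=\Psi(a)/(u_0+1)$.

For $n=6$ we have $(u_0,e_0)=(6,7)$, and there is one more main term, $\pi_pp^{-z}$. Here $\pi_p$ counts the orders of index $p$, which correspond to Frobenius-stable pairs of points. Let $\mathcal E$ be the étale $\mathbb Q$-algebra of degree $15$ attached to the Galois set of pairs. It has $r_2$ field factors, and $\pi_p$ is its number of degree-one primes above $p$. Hence
$$\zeta_L(z)=\zeta_{\mathcal E}(z)\,\zeta(7z-6)\,\Psi(z),$$
with $\Psi$ as before. The only singularity on $\operatorname{Re}z\ge1$ is a pole of order $r_2+1$ at $z=1$. Delange's Tauberian theorem for Dirichlet series with nonnegative coefficients gives $N_L(X)\sim C_LX(\log X)^{r_2}$. This proves (2). ∎
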